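# Generic boundary and lens rigidity for Lorentzian and Riemannian metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $n\ge3$, a $C^\infty$-generic simple spacetime is determined by its boundary time separation function. No stationarity, analyticity or smallness is assumed. The same proof gives Michel's boundary rigidity conjecture for generic simple Riemannian metrics. We also prove lens rigidity for generic non-trapping metrics with convex boundary, in both signatures, with arbitrary conjugate points. The competing metric need not be generic or close to the given one. In the Lorentzian boundary rigidity theorem, genericity cannot be dropped.

## 1. Introduction

### 1.1 Results

Let $M$ be a connected manifold with boundary, of dimension $n\geq3$. Metrics are $C^\infty$ unless stated otherwise. A property is *generic* if it holds on a residual set of metrics in the Whitney $C^\infty$ topology, which is the usual $C^\infty$ topology when $M$ is compact. Residual sets are dense [Hi, §2.4].

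A *chord* is an oriented geodesic segment that meets $\partial M$ exactly at its endpoints, transversally. In the Lorentzian case chords are timelike, unless explicitly called null. The *lens data* are the triples
$$\big(\dot\gamma(0)^\flat|_{T\partial M},\ \dot\gamma(\ell)^\flat|_{T\partial M},\ \ell\big)$$
for all unit speed chords $\gamma:[0,\ell]\to M$.

A *competitor* is a connected manifold $(M',g')$ of the same signature, with $\partial M'$ identified with $\partial M$ by a diffeomorphism. It is *equivalent* to $(M,g)$ if there is an isometry $M\to M'$ that is the identity on the boundary.

Suppose $M$ is a closed domain with smooth boundary in a globally hyperbolic spacetime. Write $\tau_g$ for the time separation function of that spacetime.

- $M$ is *simple* if every null geodesic through an interior point extends to a null chord, and every null chord has non-conjugate endpoints and is the only causal geodesic joining them.
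- $M$ is *weakly convex* if any two chronologically related boundary points are joined by a maximizing geodesic lying in $M$.

**Theorem A.** *A generic Lorentzian metric $g$ on $M$ has the following properties.*

*(a) Suppose $(M,g)$ is a simple domain. Then every weakly convex competitor with $\tau_{g'}=\tau_g$ on $\partial M\times\partial M$ is equivalent to it.*

*(b) Suppose $(M,g)$ is time-oriented, $\partial M$ is timelike and strictly convex in null directions, and every null geodesic through an interior point reaches $\partial M$ in both directions. Then every competitor with timelike boundary and the same lens data is equivalent to it.*

A compact Riemannian manifold is *simple* if it is non-trapping, has strictly convex boundary, and has no conjugate points.

**Theorem B.** *Let $M$ be compact. A generic Riemannian metric $g$ on $M$ has the following properties.*

*(a) If $g$ is simple, every compact competitor with the same boundary distance function is equivalent to it.*

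*(b) If $g$ is non-trapping with strictly convex boundary, every competitor with the same lens data is equivalent to it.*

Both theorems come from a statement about a single geodesic. Call a chord $\gamma$ from $p$ to $q$ *regular* if it is embedded and contains no pair of conjugate points. The lengths of nearby chords then define a smooth function $\ell_\gamma$ near $(p,q)$ in $\partial M\times\partial M$.

**Theorem C.** *For a generic metric $g$ of either signature, the germ of $\ell_\gamma$ determines $g$ near $\gamma$, for every regular chord $\gamma$.*

*Precisely, let $\gamma'$ be a regular chord from $p'$ to $q'$ in any manifold $(M',g')$ of the same signature. Let $f_0:(\partial M,p)\to(\partial M',p')$ and $f_1:(\partial M,q)\to(\partial M',q')$ be germs of diffeomorphisms with $\ell_{\gamma'}\circ(f_0\times f_1)=\ell_\gamma$. Then $f_0,f_1$ extend to an isometry from a neighborhood of $\gamma$ onto a neighborhood of $\gamma'$, taking $\gamma$ to $\gamma'$.*

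All perturbations in the proofs are conformal and compactly supported in the interior. The theorems therefore also hold generically within each conformal class, and among metrics with prescribed Taylor series at $\partial M$.

For Theorems A(a), B(a) and C we prove more. Given any compact family $\mathcal K$ of metrics (in the compact-open $C^\infty$ topology), for generic $u\in C^\infty(M)$ they hold for *all* the metrics $e^ug$, $g\in\mathcal K$.

In the setting of Uhlmann, Yang and Zhou [UYZ] we obtain the following.

**Corollary D.** *Let $\Omega\subset\mathbb R^{n-1}$ be a smooth bounded convex domain. Consider metrics on $\mathbb R^n$ equal to the Minkowski metric outside $\mathbb R\times\Omega$. A generic such metric that is uniformly $C^2$-close to Minkowski is determined, up to equivalence, by its time separation function on $\mathbb R\times\partial\Omega$, among all globally hyperbolic such metrics.*

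**Genericity is necessary in Theorems A(a) and C.** On $[0,1]\times\mathbb R^{n-1}$ take $g=-dt^2+a(t)^2|dx|^2$, where $a-1$ is a small nonzero bump function supported in $(0,1)$. This slab is conformal to a Minkowski slab, so it is simple and weakly convex. Put $H=(1+|\xi|^2/a^2)^{1/2}$. A chord with spatial momentum $\xi$ has displacement $\int_0^1\partial_\xi H\,dt$ and length $\int_0^1H^{-1}dt$. Translating the bump therefore does not change the boundary time separations. But an isometry fixing the boundary preserves the normal coordinates $(t,x)$, and hence preserves $a$.

### 1.2 Previous results

*Lorentzian metrics.* Andersson, Dahl and Howard [ADH] studied the problem for surfaces. In higher dimensions, the uniqueness theorems known to us require stationarity or analyticity. The paper [UYZ] treats stationary metrics near Minkowski under further a priori conditions. Stefanov [St] and Muñoz-Thon [MT] treat stationary metrics by reduction to magnetic systems. Lassas, Oksanen and Yang [LOY] and Yi and Zhang [YZ] treat analytic metrics. Oksanen, Rakesh and Salo [ORS] prove uniqueness for smooth time-dependent metrics when one is near Minkowski, but from wave equation measurements rather than travel times.

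*Riemannian metrics.* Michel [Mi] conjectured that simple manifolds are boundary rigid. Pestov and Uhlmann [PU] proved this for $n=2$. For $n\ge3$ it is open; see [Yi] for a recent account. The main known results are these.

- Burago and Ivanov [BI] prove it near flat and hyperbolic metrics.
- Stefanov and Uhlmann [SU1] prove uniqueness when *both* metrics are close to a generic simple metric, and for an open dense set of *pairs*. Neither statement shows that a generic metric has no inequivalent competitor. Their lens rigidity theorem [SU2] is also local in the space of metrics.
- Vargo [Va] proves lens rigidity in the analytic category.
- Stefanov, Uhlmann and Vasy [SUV] prove boundary and lens rigidity under a convex foliation condition. Amar [Am] and Lam [La] showed that simple manifolds need not satisfy this condition.

Theorems A and B give global uniqueness with no symmetry, analyticity, curvature, foliation or closeness hypothesis. They do not settle the Riemannian conjectures for every metric. They also say nothing about special metrics, such as stationary ones.

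### 1.3 Outline

A tiny, rapidly oscillating perturbation of $g$ produces an oscillation in the data. Its frequency corresponds to a Jacobi field of $g$ that vanishes at the perturbation. Section 3 shows that a competitor can reproduce this oscillation only if its own corresponding Jacobi field vanishes somewhere. The estimate uses a *fixed* number of derivatives of the competitor, however small the oscillation is. This permits a Baire category argument in $C^\infty$ (Section 4).

Section 5 turns the matching of Jacobi fields into an isometry. Section 6 passes conjugate points by a unique continuation argument in the space of chords. Section 7 proves the global theorems.

## 2. Geodesics in a tube

Put $m=n-1\ge2$ and $k=2m+4$. Let $\varepsilon=1$ in the Riemannian case and $\varepsilon=-1$ in the Lorentzian case. Write $|V|_g=\sqrt{\varepsilon g(V,V)}$. A unit vector is one with $g(V,V)=\varepsilon$. Primes always refer to the competitor.

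Let $G$ be a symmetric matrix of the given signature, in coordinates $(t,x)\in\mathbb R\times\mathbb R^m$. Put $L(v)=\varepsilon|(1,v)|_G$, wherever the radicand is positive, and let $U$ be the unit vector along $(1,v)$. Then $L_v$ is the restriction of $G(U,\cdot)$ to $\{dt=0\}$. Also $L_{vv}>0$, since $G$ is positive on $U^\perp$.

The map $v\mapsto L_v$ is injective. Indeed, if $U_1,U_2$ give the same covector, then $U_1-U_2=\mu\nabla t$, and
$$0=G(U_1-U_2,U_1+U_2)=\mu\,dt(U_1+U_2)$$
forces $\mu=0$. Thus a unit vector pointing transversally to a given side of a hypersurface is a smooth function of its tangential covector. Moreover, the Legendre transform $\mathcal H(G,\xi)$ of $L$ is a fixed smooth function on an open set of pairs $(G,\xi)$, with $\mathcal H_{\xi\xi}>0$.

Let $Q=[0,1]\times\{|x|\le1\}$, and let $\mathcal S^j$ be the space of $C^j$ symmetric $n\times n$ matrix functions on $Q$. For $g\in\mathcal S^k$, the (timelike) geodesics that are graphs over $t$ are given by the flow
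$$\Phi_t(z)=(x(t,z),\xi(t,z))\quad\text{of}\quad H(t,x,\xi)=\mathcal H(g(t,x),\xi).$$
We consider only trajectories that stay in $|x|<1$ and in the domain of $H$. Put $S_g=\Phi_1$ and
$$\Lambda_g(t,z)=\ker D_zx(t,z),$$
a Lagrangian subspace of $\mathbb R^{2m}$.

Near a trajectory without conjugate points, the length $\ell(x_0,x_1)$, as a function of the endpoints, generates $S_g$:
$$\xi(0)=-\varepsilon\,\partial_{x_0}\ell,\qquad \xi(1)=\varepsilon\,\partial_{x_1}\ell. \tag{2.1}$$
Write $D_zx=(X_1,X_2)$ in $m\times m$ blocks. For $t>0$ the matrix $X_2$ is invertible. Its determinant is positive because $X_2=tH_{\xi\xi}+o(t)$. Hence
$$\det(-\varepsilon\,\partial_{x_0}\partial_{x_1}\ell)=\det X_2(1)^{-1}>0. \tag{2.2}$$

Fix $z_0\in\mathbb R^{2m}$ and $r>0$. Let $\mathcal G=\mathcal G(z_0,r)\subset\mathcal S^k$ be the open set of $g$ for which the flow is defined on $[0,1]\times\overline B(z_0,r)$ and the trajectory of $z_0$ has no pair of conjugate points.

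For $g\in\mathcal G$, let $A(t)$ be the derivative of the Hamiltonian vector field along this trajectory. It has trace zero. For $\omega\in\mathbb R^{2m}$, let $\theta_t(\omega)=(\zeta_t(\omega),\eta_t(\omega))$ solve
$$\dot\theta_t=-A(t)^T\theta_t,\qquad\theta_1=\omega.$$
This is the transport of the covector $\omega$ by the flow. Equivalently, $(\delta x,\delta\xi)=(\eta_t,-\zeta_t)$ solves the linearized Hamilton equations. Define
$$\mathcal C_g(t)=\ker\eta_t,\qquad \mathcal C_g=\bigcup_{0\le t\le1}\mathcal C_g(t).$$
The cone $\mathcal C_g$ is closed. Also,
$$(\zeta,\eta)\mapsto DS_g(z_0)^{-1}(\eta,-\zeta)\quad\text{maps }\mathcal C_g(t)\text{ onto }\Lambda_g(t,z_0). \tag{2.3}$$

The absence of conjugate points gives
$$|s-t|\,|\omega|\le C_0\big(|\eta_s(\omega)|+|\eta_t(\omega)|\big),\qquad s,t\in[0,1]. \tag{2.4}$$
To see this, consider the linear map $\omega\mapsto(\eta_s,(\eta_t-\eta_s)/(t-s))$. It is injective for $s\ne t$. It extends continuously to $s=t$ as $(\eta_s,\dot\eta_s)$, which is injective because $H_{\xi\xi}>0$. Compactness gives (2.4).

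We will also use the following elementary observation.

**Descent.** If $\Pi,\Pi'$ are submersions with $\Pi^*g=\Pi'^*g'$, then $\ker d\Pi=\ker d\Pi'$, since both are the null space of this form. If the fibers of $\Pi$ are connected, it follows that $\Pi'=\psi\circ\Pi$ for a local isometry $\psi$.

## 3. The frequencies a metric can produce

**Proposition 3.1.** *Let $g_\nu\in\mathcal S^\infty$ converge in $C^k$ to $g\in\mathcal G$. Let $N\ge2$ be any integer, and let $\Gamma$ be a closed cone with $\Gamma\cap\mathcal C_g=\{0\}$. There are $\rho,C>0$ such that, for all large $\nu$ and all $\chi\in C_c^\infty(B(z_0,\rho))$, the function $w=\chi\circ S_{g_\nu}^{-1}$ satisfies*
$$\int_\Gamma|\theta|^{2N}|\hat w|^2\,d\theta\le C\int_{\Gamma^c}|\theta|^{2N}|\hat w|^2\,d\theta+C\|\chi\|_{H^N}^2. \tag{3.1}$$

The point is that $k$ does not depend on $N$. We use a positive commutator argument. The energy involves many derivatives in $\xi$, in which $H$ is uniformly smooth, and at most one derivative in $x$.

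*Proof.* **Step 1: the weight.** For $\omega\neq0$ set
$$t_*(\omega)=\min\Big\{1,\ \min_{0\le s\le1}\big(s+C_0|\eta_s(\omega)|/|\omega|\big)\Big\}.$$
This function takes values in $[0,1]$, is homogeneous of degree zero, and is Lipschitz on the unit sphere. Taking $s=t$ for the upper bound and using (2.4) for the lower bound, we get
$$|t-t_*(\omega)|\le C_0|\eta_t(\omega)|/|\omega|,\qquad 0\le t\le1.$$
Since $|\dot\eta_s|\le C|\omega|$, it follows that $|\eta_s|\le C|\eta_t|$ for $s$ between $t_*$ and $t$.

Choose a smooth function $\mu\ge0$, homogeneous of degree zero, that vanishes near $\mathcal C_g\setminus0$ and is large on $\Gamma\setminus0$. Define $a(t,\theta)$ by
$$a(t,\theta_t(\omega))=|\omega|^2\int_{t_*(\omega)}^t|\eta_s(\omega)|^{2N-2}ds-\mu(\omega)|\omega|^{2N}.$$
On the support of $\mu$ we have $|\eta_t|\ge c|\omega|$ for all $t$. Also $|\nabla t_*|\le C/|\omega|$ almost everywhere. The preceding bounds show that $a$ is locally Lipschitz in $\theta=(\zeta,\eta)$, with
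$$|a|\le C|\theta|^2|\eta|^{2N-2},\qquad|\nabla_\theta a|\le C|\theta|\,|\eta|^{2N-2}. \tag{3.2}$$
Put $b(\theta)=|\theta||\eta|^{N-1}$. If $\mu$ is large enough on $\Gamma$, then for some $c_0>0$,
$$\frac d{dt}a(t,\theta_t)\ge c_0\,b(\theta_t)^2,\qquad a(1,\theta)\le-|\theta|^{2N}\ \text{ on }\Gamma. \tag{3.3}$$

**Step 2: the equation.** Let $Z_\nu$ and $\Phi^\nu_t$ be the Hamiltonian field and flow of $g_\nu$. Put $z_\nu(t)=\Phi_t^\nu(z_0)$ and
$$W(t,y)=\chi\big((\Phi^\nu_t)^{-1}(z_\nu(t)+y)\big).$$
Then $W(0)$ and $W(1)$ are translates of $\chi$ and $w$. The flows preserve volume and are uniformly bi-Lipschitz. Hence $W$ is supported in $|y|\le C_1\rho$, and $\|W(t)\|_{H^1}\le C\|\chi\|_{H^1}$.

Fix a real $\chi_0\in C_c^\infty$ equal to $1$ on $|y|\le C_1$. Then
$$\partial_tW+A(t)y\cdot\nabla W+R\cdot\nabla W=0,$$
where
$$R(t,y)=\chi_0(y/\rho)\big[Z_\nu(t,z_\nu+y)-Z_\nu(t,z_\nu)-A(t)y\big].$$

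Since $H=\mathcal H(g_\nu(t,x),\xi)$, the derivatives $\partial_x^\alpha\partial_\xi^\beta Z_\nu$ are bounded near the trajectory, uniformly in $\nu$, for $|\alpha|\le k-1$ and **every** $\beta$. Write $\sigma=(\sigma_1,\sigma_2)$ for the variable dual to $(x,\xi)$, and put $K(\sigma)=\langle\sigma\rangle\langle\sigma_2\rangle^{N-1}$. We claim that, uniformly in $t$,
$$\int|\sigma||\hat R|\,d\sigma\le C(\rho+\delta_\nu),\qquad\int|\sigma|K(\sigma)^2|\hat R|\,d\sigma\le C_\rho, \tag{3.4}$$
where $\delta_\nu=\sup_t|DZ_\nu(t,z_\nu(t))-A(t)|\to0$.

The first integral is unchanged when $R$ is replaced by $\rho^{-1}R(t,\rho y)$. By Taylor's formula, this function has $C^{k-1}$ norm $O(\rho+\delta_\nu)$, and it is supported in a fixed ball. This proves the first bound. The second follows from $|\hat R|\le C_{j,\rho}\langle\sigma_1\rangle^{1-k}\langle\sigma_2\rangle^{-j}$, which holds for every $j$.

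**Step 3: the commutator.** Let $\mathcal E(t)=\int a(t,\theta)|\hat W(t,\theta)|^2d\theta$. The Fourier transform of the equation is
$$(\partial_t-A^T\theta\cdot\nabla_\theta)\hat W=-\widehat{R\cdot\nabla W}.$$
The change of variables $\theta=\theta_t(\omega)$ preserves volume, so (3.3) gives
$$\dot{\mathcal E}\ge c_0\|b\hat W\|_2^2-|\mathcal I|,\qquad \mathcal I=2\operatorname{Re}\int a\,\overline{\hat W}\;\widehat{R\cdot\nabla W}\,d\theta.$$
Since $R$ is real, symmetrizing the convolution gives
$$\mathcal I=\frac{i}{(2\pi)^{2m}}\iint\hat R(\theta-\tilde\theta)\cdot\big(a(\theta)\tilde\theta-a(\tilde\theta)\theta\big)\,\hat W(\tilde\theta)\,\overline{\hat W(\theta)}\,d\theta\,d\tilde\theta.$$
Put $\sigma=\theta-\tilde\theta$ and $B=\max(|\theta|,|\tilde\theta|)\max(|\eta|,|\tilde\eta|)^{N-1}$. By (3.2),
$$|a(\theta)\tilde\theta-a(\tilde\theta)\theta|\le|a(\theta)||\sigma|+|\theta||a(\theta)-a(\tilde\theta)|\le C|\sigma|B^2.$$
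Let $b_1(\theta)=\langle\theta\rangle\langle\eta\rangle^{N-2}$. Expanding the product gives
$$B\le(|\theta|+|\sigma|)(|\eta|+|\sigma_2|)^{N-1}\le b(\theta)+CK(\sigma)b_1(\theta).$$
The same bound holds with $\tilde\theta$ in place of $\theta$. Use one of these bounds for each factor of $B^2$. Young's inequality and (3.4) give
$$|\mathcal I|\le C(\rho+\delta_\nu)\|b\hat W\|_2^2+C_\rho\|b_1\hat W\|_2\big(\|b\hat W\|_2+\|b_1\hat W\|_2\big),$$
where $C$ is independent of $\rho$ and $\nu$.

Fix $\rho$ so that $C(\rho+\delta_\nu)\le c_0/2$ for large $\nu$. For every $\delta>0$ we have $b_1\le\delta b+C_\delta\langle\theta\rangle$. Absorbing the terms that contain $b$, we obtain
$$\dot{\mathcal E}\ge-C\|W(t)\|_{H^1}^2\ge-C\|\chi\|_{H^1}^2.$$
By (3.2), $|\mathcal E(0)|\le C\|\chi\|^2_{H^N}$. Thus $\mathcal E(1)\ge-C\|\chi\|_{H^N}^2$. Together with (3.2) and (3.3) at $t=1$, this is (3.1). ∎

## 4. The category argument

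A *marker* is a pair $(\beta,\phi)$ of smooth real functions on $Q$, with $\beta\in C_c^\infty(\operatorname{int}Q)$ and $\phi(t,x)=\zeta\cdot x+\phi_0(t)$ for some $\zeta\neq0$.

It is *adapted* to $g\in\mathcal G$ if the function $t\mapsto\phi(t,x(t,z_0))$ has positive second derivative on $[0,1]$, and has a critical point $t_g$ with $\beta(t_g,x(t_g,z_0))\ne0$. In that case define $\omega_g\in\mathcal C_g(t_g)$ by $\theta_{t_g}(\omega_g)=(\zeta,0)$. Being adapted is an open condition on $g$, and $\omega_g$ depends continuously on $g$.

For an integer $N>k$, put
$$u_\lambda=\lambda^{-N}\beta\cos(\lambda\phi).$$
Then $u_\lambda\to0$ in $C^{N-1}$ as $\lambda\to\infty$.

**Lemma 4.1.** *Let $\tilde g_\nu\to g$ in $\mathcal S^\infty$, where $g\in\mathcal G$ and the marker is adapted to $g$. Let $\lambda_\nu\to\infty$ and $g_\nu=e^{u_{\lambda_\nu}}\tilde g_\nu$. Let $\Gamma$ be a conic neighborhood of $\pm\omega_g$. There is a smooth $\chi$, supported arbitrarily near $z_0$, such that $w_\nu=\chi\circ S_{g_\nu}^{-1}$ satisfies*
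$$\int_\Gamma|\theta|^{2N}|\hat w_\nu|^2\to\infty,\qquad\sup_\nu\int_{\Gamma^c}|\theta|^{2N}|\hat w_\nu|^2<\infty,$$
*after discarding finitely many $\nu$.*

*Proof.* Choose a real $\chi$ with small support such that $d\chi(z_0)$ does not annihilate the vector $D\Phi_{t_g}(z_0)^{-1}(0,\zeta)$.

Write $\lambda=\lambda_\nu$. In this proof, $f=O(\lambda^j)$ means $|\partial_z^\alpha f|\le C_\alpha\lambda^{j+|\alpha|}$ for every $\alpha$. Let $Z,\tilde Z$ be the Hamiltonian fields of $g_\nu,\tilde g_\nu$. Let $W,\tilde W$ solve the corresponding transport equations with initial value $\chi$.

The derivative of $\mathcal H(e^uG,\xi)$ at $u=0$ is $-L/2$, which never vanishes. Hence
$$Y:=Z-\tilde Z=-\tfrac12\lambda^{1-N}L\beta\sin(\lambda\phi)\,\zeta\cdot\partial_\xi+O(\lambda^{-N}).$$
In particular, $|\partial_z^\alpha Z|\le C_\alpha\lambda^{|\alpha|-1}$ for $|\alpha|\ge1$. By differentiation and Gronwall's inequality, $(\partial_t+Z)f=O(\lambda^j)$ with $f(0)=0$ implies $f=O(\lambda^j)$. The same holds for $\tilde Z$.

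Apply this to $f=W-\tilde W$. From $(\partial_t+Z)f=-Y\tilde W$ we get $f=O(\lambda^{1-N})$. Thus $Yf=O(\lambda^{3-2N})=O(\lambda^{-N})$, and
$$(\partial_t+\tilde Z)f=\tfrac12\lambda^{1-N}L\beta\sin(\lambda\phi)\,\zeta\cdot\partial_\xi\tilde W+O(\lambda^{-N}).$$

Integrate along the $\tilde Z$-trajectory that ends at $z$ at time $1$. On the trajectories starting in $\operatorname{supp}\chi$, the phase $\phi$ has a single critical point, which is nondegenerate. Let $\Psi_\nu(z)$ be the critical value. Stationary phase with parameters [Hö, §7.7] gives
$$w_\nu=\tilde W(1)+\lambda^{1/2-N}a_\nu\sin(\lambda\Psi_\nu+\pi/4)+O(\lambda^{-N}). \tag{4.1}$$
Here $a_\nu\to a$ and $\Psi_\nu\to\Psi$ in $C^\infty$, and $a_\nu$ is supported in $S_{\tilde g_\nu}(\operatorname{supp}\chi)$. At $S_g(z_0)$ we have $d\Psi=\omega_g$, and $a\neq0$ by the choice of $\chi$.

The first and last terms of (4.1) are bounded in $H^N$. The middle term has $H^N$ norm at least $c\lambda^{1/2}$. If $\operatorname{supp}\chi$ is small, then $\pm d\Psi_\nu$ stays in a compact subset of $\operatorname{int}\Gamma\setminus0$ on $\operatorname{supp}a_\nu$. Integration by parts then bounds the Fourier transform of the middle term on $\Gamma^c$ by $C_j(\lambda+|\theta|)^{-j}$, for every $j$. Both assertions follow. ∎

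**Proposition 4.2.** *There are countably many closed sets $\mathcal B_i\subset\mathcal S^\infty$ with the following properties.*

*(i) For all $i,j$ and every compact $\mathcal K\subset\mathcal S^\infty$, there are $u\in C_c^\infty(\operatorname{int}Q)$, arbitrarily small in $C^j$, with $e^u\mathcal K\cap\mathcal B_i=\emptyset$.*

*(ii) Let $g\in\mathcal S^\infty\setminus\bigcup\mathcal B_i$, and let $g'\in\mathcal S^\infty$ be arbitrary. Suppose $S_g=S_{g'}$ on an open set $\mathcal Z$ of initial data whose trajectories have no conjugate points for either metric. Then*
$$\Lambda_g(t,z)\subset\bigcup_{0\le s\le1}\Lambda_{g'}(s,z),\qquad 0<t<1,\ z\in\mathcal Z. \tag{4.2}$$

*Proof.* Fix rational $z_0$ and $r$. Say that a marker *separates* $(g,g')\in\mathcal G\times\mathcal G$ if it is adapted to $g$ and $\omega_g\notin\mathcal C_{g'}$. For a fixed marker this is an open condition.

The space $\mathcal S^k\times\mathcal S^k$ is separable. So the pairs separated by some marker are covered by countably many closed balls $\mathcal P\subset\mathcal G\times\mathcal G$, each having one marker that separates all its pairs. For such a ball and an integer $l$, put
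$$\mathcal A=\Big\{g\in\mathcal S^\infty:\ \exists\, g'\in\mathcal S^\infty,\ (g,g')\in\mathcal P,\ \|g'\|_{C^{k+1}}\le l,\ S_g=S_{g'}\text{ on }B(z_0,r)\Big\}.$$
Let the $\mathcal B_i$ be the closures in $\mathcal S^\infty$ of all these sets, as $z_0,r,\mathcal P,l$ vary.

(i) Take $N>\max(j,k)$ and use the marker of $\mathcal P$. We claim that $e^{u_\lambda}\mathcal K$ misses $\overline{\mathcal A}$ for all large $\lambda$.

Suppose not. Multiplication by $e^{u_\lambda}$ is a homeomorphism of $\mathcal S^\infty$, and $\mathcal K$ is compact. So there are $\lambda_\nu\to\infty$ and $\tilde g_\nu\to g\in\mathcal K$ in $C^\infty$ with $g_\nu=e^{u_{\lambda_\nu}}\tilde g_\nu\in\mathcal A$. Let $g_\nu'$ be the corresponding competitors. By Arzelà–Ascoli, a subsequence converges in $C^k$ to some $g'$. Also $g_\nu\to g$ in $C^k$. Hence $(g,g')\in\mathcal P$, and $\pm\omega_g\notin\mathcal C_{g'}$.

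Choose a closed conic neighborhood $\Gamma$ of $\pm\omega_g$ that meets $\mathcal C_{g'}$ only at $0$. Proposition 3.1, applied to $g'_\nu$, shows that
$$w_\nu=\chi\circ S_{g'_\nu}^{-1}=\chi\circ S_{g_\nu}^{-1}$$
satisfies (3.1) for every $\chi$ supported near $z_0$. This contradicts Lemma 4.1.

(ii) Let $z_0\in\mathcal Z$ be rational, and take a small rational $r$. Suppose (4.2) fails at $(t_0,z_0)$. By (2.3) there is $\omega\in\mathcal C_g(t_0)\setminus\mathcal C_{g'}$. Write $\theta_{t_0}(\omega)=(\zeta,0)$. Then
$$\phi=\zeta\cdot(x-x(t,z_0))+(t-t_0)^2,$$
with any $\beta$ that is nonzero at $(t_0,x(t_0,z_0))$, separates $(g,g')$. So $g$ lies in one of the sets $\mathcal A$, a contradiction. Thus (4.2) holds for rational $z$. By continuity and compactness of $[0,1]$, it holds for all $z\in\mathcal Z$. ∎

## 5. Rigidity along one geodesic

**Proposition 5.1.** *Let $g\in\mathcal S^\infty\setminus\bigcup\mathcal B_i$ be a metric. The conclusion of Theorem C holds for every regular chord of $[0,1]\times\{|x|<1\}$ that is a graph $x=c(t)$.*

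The monotonicity in Step 1 and the focusing argument in Step 2 have close counterparts in Yi [Yi, §3], where a semidefiniteness hypothesis plays the role of (4.2).

*Proof.* **Step 0: common coordinates.** Choose coordinates $[0,1]\times\{|x|<1\}$ around $\gamma'$, with $\gamma'$ as the axis and the end faces in $\partial M'$. By (2.2) for both metrics, $\det Df_0$ and $\det Df_1$ have the same sign.

Join these two linear parts by a path in $GL_m$, and interpolate the nonlinear remainders linearly. This gives a smooth path of germs of diffeomorphisms $f_t:(\mathbb R^m,c(t))\to(\mathbb R^m,0)$. Pull $g'$ back by $(t,x)\mapsto(t,f_t(x))$, and cut it off away from the graph of $c$.

We may now assume that $g'\in\mathcal S^\infty$, that $f_0,f_1$ are the identity, and that the two length functions agree. By (2.1), $S_g=S_{g'}$ on a small ball $\mathcal Z$ around the initial datum of $\gamma$. So (4.2) holds.

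**Step 1: each $\Lambda_g(t,z)$ equals one $\Lambda_{g'}(s,z)$.** Fix $z$. For $0<t\le1$, the space $\Lambda_g(t,z)$ is the graph of the symmetric matrix $P(t)=-X_2^{-1}X_1$.

Write $D_z\xi=(\Xi_1,\Xi_2)$. Conservation of the symplectic form gives $X_2^T(\Xi_1+\Xi_2P)=-I$. Differentiating $X_1+X_2P=0$ gives $H_{\xi\xi}(\Xi_1+\Xi_2P)+X_2\dot P=0$. Therefore
$$\dot P=X_2^{-1}H_{\xi\xi}X_2^{-T}>0.$$
The same holds for the matrix $P'$ of $g'$, and $P'(1)=P(1)$.

Fix $t\in(0,1)$. By (4.2), for each $y\ne0$ there is $s(y)$ with $P'(s(y))y=P(t)y$. Here $s(y)\ne0$ because $y\neq0$, and $s(y)\neq1$ because $P'(1)>P(t)$. The number $s(y)$ is the unique root of
$$y\cdot(P'(s)-P(t))y=0,$$
and this root is simple. So $s$ is smooth in $y$. Differentiation gives
$$(y\cdot\dot P'y)\,ds=-2(P'(s)-P(t))y\cdot dy=0.$$
Since $\mathbb R^m\setminus0$ is connected, $s$ does not depend on $y$. Hence
$$\Lambda_g(t,z)=\Lambda_{g'}(s(t,z),z).$$
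The function $s(t,z)$ is smooth, $\partial_ts>0$, and $s\to1$ as $t\to1$.

**Step 2: points correspond to points.** On $(0,1)\times\mathcal Z$ consider the submersions
$$\Pi(t,z)=(t,x(t,z)),\qquad\Pi'(t,z)=(s,x'(s,z)),\qquad s=s(t,z).$$
A fiber of $\Pi$ has dimension $m$ and tangent spaces $\{0\}\times\Lambda_g(t,z)$. By Step 1, on such a fiber
$$dx'=v'\,ds,\qquad v'=\partial_sx'(s,z).$$
Exterior differentiation gives $dv'\wedge ds=0$.

Suppose $ds\ne0$ at some point of the fiber. Since $m\ge2$, the fiber has a nonzero tangent vector there that is annihilated by $ds$. It is then also annihilated by $dx'$ and $dv'$. This is impossible, because $z\mapsto(x',v')$ is a local diffeomorphism for fixed $s$.

Thus $d\Pi'$ vanishes on $\ker d\Pi$. Locally, $\Pi'=\psi\circ\Pi$ with $\psi$ a local diffeomorphism.

**Step 3: $\psi$ is an isometry.** Pull back the Poincaré–Cartan forms $\xi\cdot dx-H\,dt$ of the two metrics by $(t,z)\mapsto(t,\Phi_t z)$ and $(t,z)\mapsto(s,\Phi'_sz)$. Call the results $\alpha$ and $\alpha'$.

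Both forms have exterior derivative equal to the standard symplectic form in $z$, and both vanish on $\ker d\Pi$. So locally $\alpha'-\alpha=\Pi^*\vartheta$ for a one-form $\vartheta$. Evaluating on $\partial_t$ gives
$$|d\psi\,V|_{g'}=|V|_g+\varepsilon\,\vartheta(V),\qquad V=(1,\partial_tx).$$
By homogeneity, this holds for an open cone of vectors $V$ at each point.

Squaring shows that $\vartheta(V)|V|_g$ agrees with a quadratic polynomial on that cone. Hence $\varepsilon\,\vartheta(V)^2g(V,V)$ is the square of a polynomial. If $\vartheta\neq0$, unique factorization makes $\varepsilon g$ the square of a linear form, which is absurd. Thus $\vartheta=0$ and $\psi^*g'=g$. That is,
$$\Pi^*g=\Pi'^*g'. \tag{5.1}$$

**Step 4: the ends.** By (5.1), the map $t\mapsto s(t,z)$ preserves arclength. The two chords with initial datum $z$ have equal length, and $s\to1$ as $t\to1$. So $\Pi(t,z)$ and $\Pi'(t,z)$ have the same arclength parameter on their chords. Consequently $\Pi'$ extends smoothly to $[0,1]\times\mathcal Z$, equals $\Pi$ at $t=0,1$, and still satisfies (5.1).

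In the coordinates $(t,x,\xi)$, take a neighborhood of the central trajectory that is a product of two balls for each $t$. The fibers of $\Pi$ are connected there. Descent gives a local isometry near $\gamma$ that is the identity on the end faces and takes $\gamma$ to $\gamma'$. It is injective on $\gamma$, hence on a smaller neighborhood. ∎

**Proof of Theorem C.** A *tube* in $M$ is an embedding $\kappa:Q\to M$ such that $\kappa^{-1}(\partial M)$ consists of none, one or both of the end faces. Fix a countable family $\mathcal T$ of tubes that is $C^\infty$-dense among the tubes of each type. Every embedded subsegment of a chord is a graph joining the end faces of some tube in $\mathcal T$, after an arbitrarily small adjustment of those endpoints that lie in the interior of $M$.

Let $\mathcal R$ be the set of metrics with $\kappa^*g\notin\mathcal B_i$ for all $\kappa\in\mathcal T$ and all $i$. Each of these conditions is open, and is dense by Proposition 4.2(i). So $\mathcal R$ is residual. Proposition 5.1 proves Theorem C for $g\in\mathcal R$. ∎

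For a compact family $\mathcal K$, the condition $\kappa^*(e^u\mathcal K)\cap\mathcal B_i=\emptyset$ is likewise open and dense in $u$. Theorems A(a) and B(a) will use only $g\in\mathcal R$, so this proves the assertion about families in §1.1.

## 6. Continuation through conjugate points

Let $\mathcal X$ be the $2m$-dimensional manifold of chords of $g$. Write $\gamma_z$ and $\ell(z)$ for the unit speed chord $z\in\mathcal X$ and its length.

Suppose that every chord in an open set $\mathcal O\subset\mathcal X$ has a *partner*: a chord $\gamma'_z$ of a competitor with the same lens data. By Section 2, the partner is unique and depends smoothly on $z$. Put
$$E=\{(s,z):z\in\mathcal O,\ 0\le s\le\ell(z)\},\qquad\Pi(s,z)=\gamma_z(s),\qquad\Pi'(s,z)=\gamma_z'(s).$$
The velocity map identifies $E$ with an open subset of the unit tangent bundle of either metric. So $\Pi$ and $\Pi'$ are submersions.

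Call $z$ *matched* if $\Pi^*g=\Pi'^*g'$ at $(s,z)$ for all $s$. If $g\in\mathcal R$ and both $\gamma_z$ and $\gamma'_z$ are regular, their length functions agree. Theorem C then shows that all chords near $z$ are matched.

**Proposition 6.1.** *For generic $g$, and every competitor, the following holds. If $\mathcal O$ is connected and contains a regular chord with a regular partner, then every chord in $\mathcal O$ is matched.*

We study the normals to the set of unmatched chords, in the spirit of the analytic support theorems of Boman and Quinto [BQ]. We need two lemmas. The first uses perturbations of curvature along a geodesic, as in [KT].

**Lemma 6.2.** *Let $I=4n+1$. For generic $g$ there is no choice of a point $x$, vectors $v,e,y\in T_xM$ with $y\ne0$, and times $T_1,\dots,T_I>0$ such that:*

- *the geodesics $t\mapsto\exp_x t(v+ie)$, $0\le t\le T_i$, for $i=1,\dots,I$, are subsegments of $I$ different unoriented chords;*
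- *the Jacobi fields $J_i$ along them with $J_i(0)=0$ and $\dot J_i(0)=y$ satisfy $J_i(T_i)=0$.*

*Proof.* The parameters $\mathbf p=(x,v,e,y,T_1,\dots,T_I)$ form a manifold of dimension $4n+I$. To allow endpoints on $\partial M$, extend all metrics slightly across $\partial M$ by a fixed continuous linear extension operator [Se].

Suppose $(g_0,\mathbf p_0)$ satisfies both conditions. Each $J_i$ is normal, since it vanishes twice. The chords have only finitely many intersections and self-intersections. So each segment has an interior subarc that is traversed once and meets no other segment.

Take $u$ supported near this subarc, with $u=0$ and $du=0$ along it. The segments remain geodesics of $e^ug_0$, with the same parallel transport. The curvature term in the $i$th Jacobi equation changes by a nonzero constant multiple of the normal Hessian $B$ of $u$. This Hessian can be any symmetric field compactly supported on the subarc.

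The resulting first variations of $J_i(T_i)$ fill the $m$-dimensional normal space. Otherwise, Green's formula gives a nonzero normal Jacobi field $K$ with $\int g_0(BJ_i,K)\,dt=0$ for all such $B$. Take $B=\beta(t)(J_i\otimes K+K\otimes J_i)$, with $\beta\ge0$ a bump function. The integrand is $\beta(|J_i|^2|K|^2+g_0(J_i,K)^2)$. Its integral is positive, because the normal bundle is positive definite and nonzero Jacobi fields have isolated zeros. This is a contradiction.

Let $\mathcal J(g,\mathbf p)\in\mathbb R^{mI}$ consist of $m$ suitable coordinate components of each $J_i(T_i)$. We have found an $mI$-dimensional space $\mathcal V\subset C_c^\infty(\operatorname{int}M)$ on which $u\mapsto\mathcal J(e^ug_0,\mathbf p_0)$ has invertible derivative at $0$. This persists for $g$ in a neighborhood $\mathcal U$ of $g_0$ in the compact-open $C^\infty$ topology, and $\mathbf p$ in a compact neighborhood $\mathbf K$ of $\mathbf p_0$.

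Fix $g\in\mathcal U$. Near $\{0\}\times\mathbf K$, the solutions $(u,\mathbf p)$ of $\mathcal J(e^ug,\mathbf p)=0$ form a manifold of dimension $4n+I<mI$. Its projection to $\mathcal V$ has measure zero. Hence the set of $g\in\mathcal U$ for which $\mathcal J(g,\cdot)$ has a zero in $\mathbf K$ has empty interior. It is also closed in $\mathcal U$, so it is nowhere dense.

By second countability, countably many sets $\mathcal U\times\mathbf K$ cover all the pairs $(g_0,\mathbf p_0)$. ∎

For a closed subset $F$ of a manifold, let $\mathcal N(F)$ be its set of *exterior normals*. These are the covectors $(z,d\varrho(z))$ with $d\varrho(z)\ne0$, where $\varrho$ is smooth and $\varrho|_F$ has a local maximum at $z\in F$. The next lemma is due to Bony and Sjöstrand; see [Hö, §8.5]. We include a proof.

**Lemma 6.3.** *Let $h$ be a real smooth function near $(z_0,\theta_0)\in\mathcal N(F)$ that vanishes on $\mathcal N(F)$. Then the Hamiltonian trajectory $(z(r),\theta(r))$ of $h$ through $(z_0,\theta_0)$ lies in $\mathcal N(F)$ for small $|r|$.*

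*Proof.* Use coordinates with $z_0=0$. Let $\varrho$ define the normal, with $\varrho(0)=0$. For $j=1,2$ and small $r$, solve
$$\partial_r\varrho_r^j+h(z,d\varrho_r^j)=0,\qquad\varrho_0^j=\varrho-j|z|^2,$$
near a small closed ball $B$ centered at $0$.

The maximum points of $\varrho^j_r$ on $F\cap B$ lie near $0$. They give exterior normals, so $\partial_r\varrho^j_r=0$ at these points. The maximum value is Lipschitz in $r$ with derivative zero almost everywhere. It is therefore always $0$.

Both solutions satisfy $d\varrho_r^j(z(r))=\theta(r)$. Their difference $\varrho^1_r-\varrho^2_r$ solves a homogeneous linear transport equation with initial value $|z|^2$, and $z(r)$ is a characteristic. So the difference is nonnegative and vanishes only at $z(r)$.

At a maximum point of $\varrho_r^2$ on $F\cap B$ we have $0=\varrho^2_r\le\varrho_r^1\le0$. That point must be $z(r)$. ∎

**Proof of Proposition 6.1.** Let $g\in\mathcal R$ satisfy Lemma 6.2. Let $F$ be the closure in $\mathcal O$ of the set of unmatched chords. We know that $F\ne\mathcal O$. Suppose $F\ne\emptyset$. Since $\mathcal O$ is connected, we can touch $F$ from outside by a coordinate ball, so $\mathcal N(F)\ne\emptyset$.

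Identify $T_z\mathcal X$ with the space of normal Jacobi fields along $\gamma_z$. Each $\theta\in T_z^*\mathcal X$ corresponds to a normal Jacobi field $J$ through
$$\theta(K)=g(\dot J,K)-g(J,\dot K).$$
Thus $J(s)=0$ exactly when $\theta$ annihilates $\ker d\Pi$ at $(s,z)$.

**Step 1: if $(z_0,\theta_0)\in\mathcal N(F)$, then $J$ has at least two zeros in $[0,\ell(z_0)]$.**

Let $\varrho$ define the normal, with $\varrho(z_0)=0$. Nearby chords with $\varrho>0$ are matched.

If $J(s)\ne0$, then $(\Pi,\varrho)$ is part of a coordinate system on $E$ near $(s,z_0)$. Apply descent on the half $\{\varrho>0\}$ of a coordinate box. We get $\Pi'=\psi_s\circ\Pi$ there, where $\psi_s$ is a local isometry on a full neighborhood of $\gamma_{z_0}(s)$. For $\tilde s$ near $s$, the maps $\psi_{\tilde s}$ and $\psi_s$ agree near $\gamma_{z_0}(\tilde s)$.

Consider the property
$$\Pi'=\psi_s\circ\Pi\quad\text{on a full neighborhood of }(s,z_0). \tag{6.1}$$
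Both $\Pi'(\cdot,z)$ and $\psi_s\circ\Pi(\cdot,z)$ are $g'$-geodesics. By uniqueness of geodesics, (6.1) defines an open and closed subset of $\{s:J(s)\ne0\}$.

It holds at any endpoint where $J\neq0$. Indeed, there $\psi_s$ is the identity on $\partial M$, so the two geodesics have the same tangential covector at the same parameter value.

Suppose $J$ has at most one zero. Then (6.1) holds wherever $J\neq0$. If there is no zero, all chords near $z_0$ are matched, contrary to $z_0\in F$.

If there is one zero $s_1$, choose a neighborhood $[a,b]$ of $s_1$ in $[0,\ell(z_0)]$ so short that $\gamma_{z_0}|_{[a,b]}$ and $\gamma'_{z_0}|_{[a,b]}$ are embedded and have no conjugate points. We can arrange that the first is a graph joining the faces of a tube in $\mathcal T$. Map neighborhoods of its endpoints in these faces to $M'$ by $\psi_a$ and $\psi_b$. For a face in $\partial M$, use the boundary identification instead.

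A nearby chord $\gamma_z$ crosses the faces at times $a(z),b(z)$. By (6.1), its partner passes through the corresponding points at the same times. So the length functions of the two short segments agree. Proposition 5.1 gives an isometry taking $\gamma_z|_{[a(z),b(z)]}$ to $\gamma'_z|_{[a(z),b(z)]}$ for all nearby $z$. Together with (6.1), this shows again that all chords near $z_0$ are matched. This contradiction proves Step 1.

**Step 2: two zeros contradict Lemma 6.2.**

Choose $(z_0,\theta_0)\in\mathcal N(F)$ whose Jacobi field has the smallest possible number of zeros, and call them $s_1<s_2<\cdots$. At each zero, $\dot J\ne0$. A nearby Jacobi field therefore has at most one zero near each $s_i$, and no others. By minimality, every nearby exterior normal has a zero near each $s_i$.

Extend $g$ slightly across $\partial M$ if necessary. Consider the manifold of triples $(s,z,\xi)$, where $\xi\in T^*_{\gamma_z(s)}M$ is nonzero and $\xi(\dot\gamma_z(s))=0$. Define
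$$\iota(s,z,\xi)=(z,\ \xi\circ\partial_z\Pi(s,z))\in T^*\mathcal X,\qquad\varpi(s,z,\xi)=(\gamma_z(s),\xi)\in T^*M.$$
The covector $\iota(s,z,\xi)$ corresponds to the Jacobi field with $J(s)=0$ and $\dot J(s)=\xi^\sharp$. Since $\xi\ne0$, the map $\iota$ is an immersion.

Let $\mathcal Y$ be the image under $\iota$ of a small neighborhood of $(s_1,z_0,\xi_1)$, where $\xi_1=\dot J(s_1)^\flat$. This submanifold contains all exterior normals near $(z_0,\theta_0)$.

The canonical one-forms of $T^*\mathcal X$ and $T^*M$ pull back under $\iota$ and $\varpi$ to the same form $\xi\circ d\Pi$. Consequently, if an immersed curve lies in a fiber of $\varpi$, its image under $\iota$ is symplectically orthogonal to $T\mathcal Y$. The velocity of that image is then $\sum a_j(r)X_{h_j}$, where the $h_j$ are defining functions of $\mathcal Y$ and the $X_{h_j}$ are their Hamiltonian fields. Extend the $a_j$ smoothly off the curve. The curve becomes a trajectory of $h=\sum a_jh_j$, which vanishes on $\mathcal Y$. By Lemma 6.3, any such curve through $(z_0,\theta_0)$ stays in $\mathcal N(F)$ for a short time.

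Put $x=\gamma_{z_0}(s_1)$, $v=\dot\gamma_{z_0}(s_1)$ and $y=\dot J(s_1)$. Since $n\ge3$, there is $e\ne0$ orthogonal to $v$ and $y$. The chords through $x$ in the directions $v+re$, with the fixed covector $\xi_1$, form an immersed curve in a fiber of $\varpi$.

So for every small $r$, the Jacobi field along this chord that vanishes at $x$ with derivative $y$ vanishes again, near $s_2$. These chords are different as unoriented chords, because reversal is a continuous involution of $\mathcal X$ without fixed points. After rescaling $e$, this contradicts Lemma 6.2. Hence $F=\emptyset$. ∎

## 7. The global theorems

A *probe* means any chord in the Riemannian case, and a future-directed null chord in the Lorentzian case. Closeness of chords refers to affine parametrization on $[0,1]$.

Under the hypotheses of each part of Theorems A and B, every nonzero vector (respectively, every future null vector) at an interior point is tangent to a probe. In Theorem A(a) this is part of the definition. In the other cases, transversality at the boundary follows from strict convexity.

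**Lemma 7.1.** *Under these hypotheses, suppose that all chords sufficiently close to any given probe have partners and are matched. Then the competitor is equivalent to $(M,g)$.*

*Proof.* Let $v\in T_xM$ be tangent to a probe, where $x$ may lie on $\partial M$. In a local orthonormal frame, take a small neighborhood $O\times B$ of $(x,v)$, with $B$ a ball. In the Lorentzian case keep only the timelike part of $B$, which is convex. Descent gives a local isometry $\psi_{x,v}:O\to M'$ with $\Pi'=\psi_{x,v}\circ\Pi$ on these directions. It maps interior points to interior points and is the identity on $O\cap\partial M$.

For probe directions $(\tilde x,\tilde v)$ near $(x,v)$, we have $\psi_{\tilde x,\tilde v}=\psi_{x,v}$ near $\tilde x$. At an interior point, the probe directions form a sphere $S^{n-1}$ or $S^{n-2}$, which is connected. So the germ of $\psi_{x,v}$ does not depend on $v$. Every boundary point is an endpoint of a probe, because probe directions span the tangent space. We obtain a local isometry $\psi:M\to M'$ that is the identity on $\partial M$ and preserves interiors.

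Suppose $\psi(x_1)=\psi(x_2)$ for interior points $x_1,x_2$. Choose probes through them whose images have the same velocity at that point. Following the images backwards, they first reach $\partial M'$ at the same parameter, point and velocity. The same is then true of the probes. Hence $x_1=x_2$.

Finally, every (null) geodesic segment in $\operatorname{int}M'$ through $\psi(x)$ lies in the image of a probe through $x$. Any two points of the connected manifold $\operatorname{int}M'$ are joined by a broken (null) geodesic. So $\psi$ is onto. ∎

**Proof of Theorems A(b) and B(b).** Fix $p\in\partial M$, and let $v\in T_pM$ be the initial vector of a probe. The (timelike) vectors near $v$ with base point on $\partial M$ form a connected set. Their chords therefore lie in one component of $\mathcal X$, and this component is locally constant in $v$.

The initial directions of probes at $p$ form an open hemisphere of $S^{n-1}$ or $S^{n-2}$, which is connected. So the component does not depend on $v$. Call it $\mathcal O_p$.

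Let $v$ approach a direction tangent to $\partial M$. By strict convexity, $\mathcal O_p$ contains chords $t\mapsto\exp_p(tV)$, $0\le t\le1$, with $V$ arbitrarily small. The initial vector $V'$ of the partner satisfies
$$g'(V',\cdot)=g(V,\cdot)\ \text{ on }T_p\partial M,\qquad g'(V',V')=g(V,V).$$
Since $T_p\partial M$ is nondegenerate for $g'$, the vector $V'$ is small too. Both chords are then regular. By Proposition 6.1, all chords in $\mathcal O_p$ are matched. Lemma 7.1 completes the proof. ∎

**Proof of Theorems A(a) and B(a).** Let $g\in\mathcal R$. Write $d$ for the common boundary distance or time separation function. Call a curve *optimal* if it realizes the distance or time separation between its endpoints.

*Chords near a probe are regular and uniquely optimal.* This is standard for simple Riemannian manifolds. In the Lorentzian case we use two facts about globally hyperbolic spacetimes [ON, Ch. 14]: causally related points are joined by a maximizing geodesic, and no future-inextendible causal curve stays in a compact set.

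Suppose timelike chords $\gamma_j$ tend to a null chord $\gamma$, and $\sigma_j\ne\gamma_j$ are causal geodesics with the same endpoints, parametrized on $[0,1]$. The $\sigma_j$ lie in a fixed compact causal diamond. Their initial velocities are bounded, since otherwise a rescaled limit would be imprisoned in that diamond. A subsequence converges to a causal geodesic with the endpoints of $\gamma$, which must be $\gamma$. This contradicts the non-conjugacy of those endpoints.

So chords near $\gamma$ are the unique maximizers between their endpoints, and these endpoints are not conjugate. Such chords are regular, because a geodesic is not optimal past a conjugate point.

Now fix a chord $\gamma$ near a probe. Near its pair of endpoints, $d=\ell_\gamma$ is smooth, with nondegenerate mixed Hessian by (2.2). For each nearby pair $(p,q)$, choose an optimal curve $\gamma'_{pq}$ in $M'$. It exists by compactness or by weak convexity.

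*The curve $\gamma'_{pq}$ meets the boundary only at its ends.* An intermediate boundary point $o$ would satisfy $d(p,o)+d(o,q)=d(p,q)$, with both terms positive. Then $o$ would be an intermediate point of the unique optimal $g$-chord from $p$ to $q$, which is impossible. In particular, $\gamma'_{pq}$ is a geodesic.

*It is transversal.* Let $U'$ be its initial unit vector. Vary the curve by flows of vector fields tangent to $\partial M'$. The first variation formula gives
$$g'(U',\cdot)|_{T_p\partial M}=-\varepsilon\,\partial_pd(p,q). \tag{7.1}$$
For fixed $p$, these covectors fill an open set as $q$ varies.

Suppose one such vector $U'_0$ were tangent to the boundary. By the Cauchy–Schwarz inequality (reversed, in the Lorentzian case), the nonzero linear function $\xi\mapsto\xi(U_0')$ would attain an extremum on this open set. That is impossible. The same argument applies at $q$. Thus $\gamma'_{pq}$ is a chord. By (7.1) and its analogue at $q$, it is the partner of the $g$-chord from $p$ to $q$.

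*It is regular.* By (7.1), $U'$ depends smoothly on $(p,q)$. Differentiate
$$\exp'_p\big(d(p,q)\,U'(p,q)\big)=q$$
in $q$. The range of the differential of $\exp'_p$ contains $T_q\partial M'$. It also contains the transversal final velocity. So the endpoints are not conjugate. Being optimal, $\gamma'_{pq}$ is therefore regular.

By Theorem C, $\gamma$ is matched. Lemma 7.1 completes the proof. ∎

**Proof of Corollary D.** For any metric in the class, a geodesic that leaves $\mathbb R\times\overline\Omega$ continues as a straight line and cannot return. So every globally hyperbolic competitor is weakly convex. A line tangent to the cylinder is a geodesic that misses its interior, so geodesics through interior points meet the boundary transversally.

Let $g$ be $\delta$-close to Minkowski in $C^2$, with $\delta$ small. Its causal curves satisfy $|dx/dt|\le2$, so it is globally hyperbolic. For $|\dot x|\le3$, geodesics parametrized by $t$ solve $\ddot x=F(t,x,\dot x)$ with $\|F\|_{C^1}=O(\delta)$. Null geodesics therefore cross the cylinder in a bounded time $T_0$.

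For $0<t-t_0\le T_0$, the map $\dot x(t_0)\mapsto(x(t)-x(t_0))/(t-t_0)$ is $C^1$-close to the identity on the ball of radius $2$. It is thus an injective local diffeomorphism. Hence the cylinder is simple. Apply Theorem A(a) in the class of metrics with the Minkowski Taylor series at the boundary. ∎

## References

[Am] S. Amar, *A simple manifold with no convex foliation in three dimensions and above*, arXiv:2611.39351.

[ADH] L. Andersson, M. Dahl, R. Howard, *Boundary and lens rigidity of Lorentzian surfaces*, Trans. Amer. Math. Soc. 348 (1996).

[BI] D. Burago, S. Ivanov, *Boundary rigidity and filling volume minimality of metrics close to a flat one*, Ann. of Math. 171 (2010); *Area minimizers and boundary rigidity of almost hyperbolic metrics*, Duke Math. J. 162 (2013).

[BQ] J. Boman, E. T. Quinto, *Support theorems for real-analytic Radon transforms*, Duke Math. J. 55 (1987).

[Hi] M. Hirsch, *Differential Topology*, Springer, 1976.

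[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[KT] W. Klingenberg, F. Takens, *Generic properties of geodesic flows*, Math. Ann. 197 (1972).

[La] K. Lam, *Simple manifolds need not admit strictly convex foliations*, arXiv:2611.39358.

[LOY] M. Lassas, L. Oksanen, Y. Yang, *Determination of the spacetime from local time measurements*, arXiv:1412.1350.

[Mi] R. Michel, *Sur la rigidité imposée par la longueur des géodésiques*, Invent. Math. 65 (1981).

[MT] S. Muñoz-Thon, *Scattering rigidity for standard stationary manifolds via timelike geodesics*, arXiv:2404.09449.

[ON] B. O'Neill, *Semi-Riemannian Geometry*, Academic Press, 1983.

[ORS] L. Oksanen, Rakesh, M. Salo, *Semiglobal uniqueness for the Lorentzian Calderón problem*, arXiv:2608.13116.

[PU] L. Pestov, G. Uhlmann, *Two dimensional compact simple Riemannian manifolds are boundary distance rigid*, Ann. of Math. 161 (2005).

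[Se] R. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[St] P. Stefanov, *The Lorentzian scattering rigidity problem and rigidity of stationary metrics*, arXiv:2212.13213.

[SU1] P. Stefanov, G. Uhlmann, *Boundary rigidity and stability for generic simple metrics*, J. Amer. Math. Soc. 18 (2005).

[SU2] P. Stefanov, G. Uhlmann, *Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds*, J. Differential Geom. 82 (2009).

[SUV] P. Stefanov, G. Uhlmann, A. Vasy, *Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge*, Ann. of Math. 194 (2021).

[UYZ] G. Uhlmann, Y. Yang, H. Zhou, *Travel time tomography in stationary spacetimes*, arXiv:2008.00347.

[Va] J. Vargo, *A proof of lens rigidity in the category of analytic metrics*, Math. Res. Lett. 16 (2009).

[Yi] Y. Yi, *Rigidity of simple Riemannian manifolds from semidefinite boundary Hessians of distance difference functions*, arXiv:2612.02842.

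[YZ] Y. Yi, Y. Zhang, *Time separation and scattering rigidity for analytic Lorentzian manifolds*, arXiv:2511.00832.
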